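\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\He}{\mathscr H}
\newcommand{\Hh}{\widehat{\mathscr H}}
\newcommand{\Sc}{\mathscr S}
\newcommand{\Cat}{\mathcal C}
\newcommand{\CO}{\mathcal O}
\newcommand{\CL}{\mathcal L}
\newcommand{\FS}{\mathfrak S}
\newcommand{\Ft}{\mathfrak t}
\newcommand{\Fm}{\mathfrak m}
\newcommand{\Ba}{\mathbf a}
\newcommand{\Bb}{\mathbf b}
\newcommand{\BA}{\mathbf A}
\newcommand{\BB}{\mathbf B}
\newcommand{\BH}{\mathbf H}
\newcommand{\BM}{\mathbf M}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Homl}{\operatorname{Hom}_{\mathrm{loc}}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
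\newcommand{\Id}{\operatorname{Id}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Sp}{\operatorname{sp}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Std}{\operatorname{Std}}
\newcommand{\cmod}{\operatorname{-mod}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\def\para{\refstepcounter{thm}\par\medskip\noindent\textbf{\thethm.} }
\def\remark{\refstepcounter{thm}\par\medskip\noindent\textbf{Remark \thethm.} }
\def\examples{\refstepcounter{thm}\par\medskip\noindent\textbf{Examples \thethm.} }
\numberwithin{equation}{thm}

\begin{document}

\title[Hodge structures and graded induction]
{Mixed Hodge Structures and Graded Induction and Restriction Functors for Ariki-Koike Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, at complex roots of unity, a module over the Ariki-Koike algebra is gradable for the Khovanov-Lauda-Rouquier grading if and only if its local system underlies an admissible variation of mixed Hodge structure, and we describe the category of these variations. As applications, we compute the Hodge numbers of all simple modules, and we construct associative graded lifts of parabolic induction and restriction, including the tensor product for $q$-Schur algebras.
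\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

Let $\He_{n,r}$ denote the complex Hecke algebra of the reflection group $G(r,1,n)$, with parameters which are roots of unity, and let $\Sc_{n,r}$ be its cyclotomic $q$-Schur algebra \cite{DJM}. In \cite{W}, Wada constructed induction and restriction functors between $\Sc_{n-1,r}$ and $\Sc_{n,r}$, and categorified a Fock space of level $r$ with them. This is parallel to the work of Shan \cite{Sh} on the functors of Bezrukavnikov and Etingof \cite{BE}. The quantum parameter of the Fock space is accounted for by a grading. Brundan and Kleshchev \cite{BK1} and Rouquier \cite{R} showed that $\He_{n,r}$ is a cyclotomic Khovanov-Lauda-Rouquier (KLR) algebra, and its graded decomposition numbers are given by the canonical basis \cite{BK2}.

This grading comes from a change of generators, and the braid generators are not homogeneous. Thus it is not clear what the grading means for a representation of the braid group. Nor is it clear whether the grading is compatible with the parabolic subalgebra $\He_{m,r}\otimes\He_k$ of $\He_{m+k,r}$, where $\He_k$ is the Hecke algebra of $\FS_k$. Graded induction and restriction are known for $k=1$ (\cite{BK2}, \cite{SW}) and for the parabolic subalgebras of the affine Hecke algebra \cite{KL}. We know of no graded lift for general $k$, even when $r=1$.

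Independently, Hodge structures on braid group representations have been studied by several authors. McMullen \cite{Mc} treated the Burau representation. Belkale, Fakhruddin and Mukhopadhyay \cite{BFM} gave an algorithm for the Hodge numbers of the KZ local systems and conformal blocks of $\mathfrak{sl}_N$, and Godfard \cite{G} treated modular functors. The weights of KZ local systems are the subject of recent conjectures of Belkale and Fakhruddin \cite{BF}. For Hecke algebras, Venkateswaran \cite{V} computed signatures in the semisimple case of type $A$, and Bowman, Norton and Simental \cite{BNS} classified the unitary modules.

In this paper, we show that the graded representation theory of $\He_{n,r}$ is the mixed Hodge theory of its local systems, and we use this to grade the parabolic functors.

In \S1 and \S2, we collect what we need about KLR algebras and about variations of mixed Hodge structure. In \S3, we regard modules as local systems on the space of $n$ points in $\CC^\times$, and put a canonical mixed Hodge structure on the completed affine Hecke algebra. This step adapts ideas of Simpson \cite{Si}, of Hain and Zucker (\cite{HZ}, \cite{H}), and of D'Addezio and Esnault \cite{DE}.

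In \S4, we prove the main result (Theorem \ref{Thm main}). The weight filtration of the Hecke algebra is the filtration by KLR degree, and \emph{a module is gradable if and only if it underlies an admissible variation of mixed Hodge structure}. More precisely, we describe the category of these variations in terms of graded modules. The only period computation is in rank two. It is close to the computation of hypergeometric Hodge numbers in \cite{F}.

In \S5, we express the Hodge numbers and the signature of every simple module through its graded character, and hence through the canonical basis of the Fock space (Theorem \ref{Thm Hodge numbers}). In \S6, we construct graded lifts of induction and restriction for all the subalgebras $\He_{m,r}\otimes\He_k$, and prove that they are associative (Theorem \ref{Thm graded Res}). In \S7, we transfer them to cyclotomic $q$-Schur algebras and to category $\CO$. In particular, the tensor product of polynomial representations of quantum $GL_N$ at a root of unity has an associative graded lift (Corollary \ref{Cor Schur}).

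All our results are over $\CC$, and we prove nothing in positive characteristic. The KLR grading is taken in the normalization where the dots are logarithms of the Jucys-Murphy elements.

\medskip

\textit{Notation and conventions:} Modules are finite dimensional left modules unless we say otherwise. A module over a graded algebra is \emph{gradable} if it admits a compatible grading. A \emph{graded lift} of a functor $B\otimes{}?$ is given by a grading of the bimodule $B$. These notions do not change if the grading of the algebra is moved by an inner automorphism. For $x\in\QQ/\ZZ$, we put $\zeta(x)=\exp(2\pi\sqrt{-1}\,x)$, we write $\{x\}$ for the representative in $[0,1)$, and we put $\|x\|=\min(\{x\},\{-x\})$. The symbol $\Homl$ denotes homomorphisms of local systems.

\section{Review of Ariki-Koike algebras and their gradings}

In this section, we recall the KLR grading, and refine it to a bigrading.

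\para
Fix $\kappa\in\QQ\setminus\ZZ$ and put $q=\exp(\pi\sqrt{-1}\,\kappa)$. Let $e\geq2$ be the order of $q^2=\zeta(\kappa)$. The affine Hecke algebra $\He_n^{\mathrm{aff}}$ is generated by $T_1,\dots,T_{n-1}$ and commuting invertible elements $L_1,\dots,L_n$, subject to the braid relations for the $T_k$ and
\[
(T_k-q)(T_k+q^{-1})=0,\quad T_kL_kT_k=L_{k+1},\quad T_kL_j=L_jT_k\ \ (j\neq k,k+1).
\]
Fix roots of unity $Q_c=\zeta(\rho_c)$ for $1\leq c\leq r$. The Ariki-Koike algebra $\He_{n,r}$ is the quotient of $\He_n^{\mathrm{aff}}$ by $\prod_c(L_1-Q_c)$. For $r=1$ and $Q_1=1$, it is the Hecke algebra $\He_n$ of $\FS_n$.

Choose a finite set $I\subset\QQ/\ZZ$ which contains $0$ and the $\rho_c$, and is stable under adding $\kappa$. Let $\Cat_n$ be the category of $\He_n^{\mathrm{aff}}$-modules on which the eigenvalues of all $L_j$ lie in $\zeta(I)$. It contains $\He_{n,r}\cmod$.

\para
Let $\Hh_n$ be the inverse limit of the images of $\He_n^{\mathrm{aff}}$ in $\End_\CC(M)$, for $M\in\Cat_n$. It contains
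\[
P=\bigoplus_{\Ba\in I^n}\CC[[y_1,\dots,y_n]]\,1_\Ba,
\quad\text{where}\quad L_j=\sum_\Ba\zeta(a_j)\exp(y_j)1_\Ba .
\]
The elements $T_w$ $(w\in\FS_n)$ form a basis of $\Hh_n$ as a left and as a right $P$-module. Let $\Fm$ be the radical of $P$, and $K$ its total ring of fractions. The group $\FS_n$, with simple reflections $s_k$, permutes the $y_j$ and the entries of $\Ba$. The polynomial representation embeds $\Hh_n$ in its central localization $K\rtimes\FS_n$ by
\begin{equation}\label{DL}
T_k=c_k+(q-c_k)s_k,\qquad c_k=\frac{q-q^{-1}}{1-L_k/L_{k+1}} .
\end{equation}
Put $\ve(a,b)=1$ if $b=a+\kappa$, and $\ve(a,b)=0$ otherwise. Define $\psi_k$ by
\[
1_\Ba\psi_k=
\begin{cases}
1_\Ba(y_k-y_{k+1})^{-1}(s_k-1)&\text{if }a_k=a_{k+1},\\
1_\Ba(y_{k+1}-y_k)^{\ve(a_k,a_{k+1})}s_k&\text{if }a_k\neq a_{k+1}.
\end{cases}
\]
By \eqref{DL}, this is $1_\Ba(T_k-q)$ in the first case and $1_\Ba(T_k-c_k)$ in the second, up to a unit of $P$. Thus $P+PT_k=P+P\psi_k$.

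The elements $1_\Ba$, $y_j$, $\psi_k$ generate the KLR algebra $R_n$ of the quiver with arrows $a\to a+\kappa$, in its faithful polynomial representation (\cite{KL}, \cite{R}). It is graded by $\deg1_\Ba=0$, $\deg y_j=2$ and
\[
\deg\psi_k1_\Ba=
\begin{cases}
-2&\text{if }a_k=a_{k+1},\\
\ve(a_k,a_{k+1})+\ve(a_{k+1},a_k)&\text{if }a_k\neq a_{k+1}.
\end{cases}
\]
The algebra $\Hh_n$ is the completion of $R_n$. The algebra $\He_{n,r}$ is the graded quotient by the elements $y_1^{m(a_1)}1_\Ba$, where $m(a)=\sharp\{c\mid\rho_c=a\}$. This is the isomorphism of \cite{BK1} and \cite{R}, with the logarithmic choice of dots allowed in \cite{We}.

\para
For $x\in\QQ/\ZZ$ and $\Ba\in I^n$, put
\[
\sigma(x)=
\begin{cases}
1&\text{if }0<\{x\}<\|\kappa\|,\\
1/2&\text{if }\{x\}=\|\kappa\|,\\
0&\text{otherwise,}
\end{cases}
\qquad
h(\Ba)=\sum_{j<l}\sigma(a_j-a_l).
\]
We give an element of $1_\Bb R_n1_\Ba$ of degree $d$ the bidegree
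\begin{equation}\label{bidegree}
\big(h(\Bb)-h(\Ba)-d/2,\ \ h(\Ba)-h(\Bb)-d/2\big).
\end{equation}
Then $y_j$ has bidegree $(-1,-1)$. With $x=a_k-a_{k+1}$, the bidegree of $\psi_k1_\Ba$ is
\begin{equation}\label{table}
\begin{cases}
(1,1)&\text{if }x=0,\\
(0,0)&\text{if }\|x\|>\|\kappa\|,\\
(-1,1)&\text{if }0<\{x\}<\|\kappa\|,\\
(-1,0)&\text{if }\{x\}=\|\kappa\|<1/2,\\
(-1,-1)&\text{if }\{x\}=\|\kappa\|=1/2,
\end{cases}
\end{equation}
and replacing $x$ by $-x$ exchanges the two entries. In particular, \eqref{bidegree} is a $\ZZ^2$-grading.

Define $\vf_k\in\Hh_n$ by $1_\Ba\vf_k=1_\Ba s_k$ if $a_k=a_{k+1}$, and $1_\Ba\vf_k=1_\Ba\psi_k$ otherwise.

\begin{lem}\label{Lemma intertwiners}\
\begin{enumerate}
\item[(i)] We have $\{z\in\Hh_n\mid zf=s_k(f)z\text{ for all }f\in P\}=P\vf_k$.
\item[(ii)] Let $g_k\in1+\Fm$, and assume that the elements $g_ks_k$ satisfy the Coxeter relations. Then there is $u\in1+\Fm$ such that $g_ks_k=us_ku^{-1}$ for all $k$.
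\end{enumerate}
\end{lem}

\begin{proof}
The left side of (i) is $\Hh_n\cap Ks_k$. The basis $\{T_w\}$ is triangular with respect to $\{w\}$, with diagonal entries invertible in $K$. Hence $\Hh_n\cap(K+Ks_k)=P+P\psi_k$, and (i) follows from the definition of $\psi_k$. In (ii), the $g_k$ define a cocycle of $\FS_n$ with values in $1+\Fm$. This group is a $\QQ$-vector space, so the cocycle has the form $w\mapsto u\,w(u)^{-1}$.
\end{proof}

\section{Review of variations of mixed Hodge structure}

In this section, we state the results from Hodge theory which we use, and deduce one lemma from them.

\para
A mixed Hodge structure (MHS) always has complex coefficients. By \cite{D2}, it is the same thing as a bigraded space $E=\bigoplus E^{p,p'}$ with an automorphism $\delta$ such that
\begin{equation}\label{delta}
(\delta-1)E^{p,p'}\subset\bigoplus_{i<p,\ i'<p'}E^{i,i'} .
\end{equation}
Here $F^p=\bigoplus_{i\geq p}E^{i,i'}$ and $W_d=\bigoplus_{i+i'\leq d}E^{i,i'}$, and the description is compatible with tensor products. We call $(p,p')$ the \emph{type}. A \emph{Hodge class} is a vector of type $(0,0)$ fixed by $\delta$.

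Let $Y$ be a smooth connected quasi-projective variety. A \emph{variation} on $Y$ means a direct summand of the complexification of an admissible graded-polarizable real variation of mixed Hodge structure, with quasi-unipotent monodromy at infinity. Variations form an abelian category, which contains every MHS as a constant object. It has tensor products, duals, pull-backs, and a complex conjugation which exchanges $p$ and $p'$. A pure variation carries a flat Hermitian form of sign $(-1)^p$ on the part of type $(p,p')$. The following facts are known.

\begin{itemize}
\item[(V1)] The local system of a pure variation is semisimple. Each irreducible summand underlies a pure variation, unique up to a shift of types (\cite[1.12, 1.13]{D1}).
\item[(V2)] For a variation $V$, each $H^i(Y,V)$ is an MHS, and $H^0(Y,V)$ is a constant subvariation of $V$. Every Hodge class in $H^1(Y,V)$ is the class of an extension of variations $0\to V\to V'\to\CC\to0$ (\cite{SZ}, \cite{Sa}; see also \cite{DE}).
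\item[(V3)] Let $S$ be an irreducible local system with quasi-unipotent monodromy at infinity. Assume that only finitely many semisimple local systems have their local monodromies at infinity in the closures of the conjugacy classes of those of $S$. Then $S$ underlies a pure variation (\cite{Si}, \cite{Mo}; see \cite[\S8]{CS}, \cite[\S1.5]{L}).
\end{itemize}
By (V2), $\Homl(V,V')$ is an MHS, its Hodge classes are the morphisms of variations, and the evaluation $\Homl(V,V')\otimes V\to V'$ is a morphism.

\para
A \emph{degeneration} in $Y$ with base $Y'$ is a rational map $f:(\CC^\times)^l\times Y'\dashrightarrow Y$ which, over each compact subset of $Y'$, is regular when the coordinates $t_1,\dots,t_l$ are small. Nearby cycles give an exact tensor functor $\Sp_f$ from variations on $Y$ to variations on $Y'$, which fixes constant objects. It has the following properties (\cite{Sc}, \cite{CK}, \cite{K}, \cite{Sa}).

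\begin{itemize}
\item[(V4)] The local system of $\Sp_fV$ is that of $f(t,\cdot)^*V$ for small positive $t$. Let $\gamma_j$ be the monodromy of $t_j$ around $0$. Its semisimple part is an automorphism of $\Sp_fV$, and the logarithm $N_j$ of its unipotent part is a morphism of type $(-1,-1)$. The Hodge filtration is the limit of $\exp(-\sum_jN_j\log t_j/2\pi\sqrt{-1})F$, so it has the same ranks as $F$. The weight filtration is the monodromy filtration of $\sum_jN_j$ relative to $W$.
\item[(V5)] The functor $\Sp_f$ commutes with pull-back along morphisms to $Y'$. It can be computed in stages, letting the $t_j$ tend to $0$ in any order.
\end{itemize}
When $Y'$ is a point, we write $\Psi_f$ for $\Sp_f$. Thus $\Psi_f(V)$ is an MHS on a fiber of $V$. We allow $l=0$.

\begin{lem}\label{Lemma generation}
Let $V$ be a variation and $E\subset\Psi_f(V)$ a sub-MHS. Then the local subsystem generated by $E$ is a subvariation of $V$.
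\end{lem}

\begin{proof}
Let $V'$ be a minimal subvariation with $E\subset\Psi_f(V')$. Suppose that $E$ does not generate $V'$. Then some non-zero homomorphism from $V'$ to an irreducible local system $S$ kills $E$. By (V1), $S$ underlies a pure variation. The kernel $E_0$ of $\Homl(V',S)\to\Hom_\CC(E,\Psi_f(S))$ is a non-zero MHS. The kernel of the morphism $V'\to S\otimes E_0^*$ is then a smaller subvariation whose limit contains $E$. This is a contradiction.
\end{proof}

\section{A mixed Hodge structure on the Hecke algebra}

In this section, we construct an MHS on $\Hh_n$. The KLR grading is not used yet.

\para
Let $X_n$ be the variety of $n$-element subsets of $\CC^\times$, with a base point $0<z_1<\dots<z_n$. Let $T_k\in\pi_1(X_n)$ be the counterclockwise half twist of $z_k$ and $z_{k+1}$. Let $L_j$ move $z_j$ once counterclockwise along the circle $|z|=z_j$. Loops act on flat sections by analytic continuation. Then $\He_n^{\mathrm{aff}}$ is the quotient of $\CC[\pi_1(X_n)]$ by the quadratic relations, so $\Cat_n$ is a category of local systems on $X_n$. A \emph{Hecke variation} is a variation on $X_n$ whose local system lies in $\Cat_n$.

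We write $\Psi$ for the limit along the degeneration
\begin{equation}\label{corner}
z_j=t_jt_{j+1}\cdots t_n\qquad(1\leq j\leq n).
\end{equation}
Here $\gamma_j=L_1\cdots L_j$. Hence, by (V4), each $1_\Ba$ acts on $\Psi(V)$ as a morphism of MHS, and each $y_j$ as a morphism of type $(-1,-1)$.

\begin{prop}\label{Prop existence}
Every simple object of $\Cat_n$ underlies a pure variation, and every object of $\Cat_n$ is a quotient of the local system of a Hecke variation.
\end{prop}

\begin{proof}
Compactify the space of ordered configurations by blowing up $(\PP^1)^n$. Along a boundary divisor, some $k$ points collide in $\CC^\times$, at $0$, or at $\infty$. The local monodromy is accordingly conjugate to $(T_1\cdots T_{k-1})^k$, to $L_1\cdots L_k$, or to $(L_{n-k+1}\cdots L_n)^{-1}$. The first is the product of the Jucys-Murphy elements of $\He_k$, so its eigenvalues are powers of $q$. Thus the objects of $\Cat_n$ are quasi-unipotent at infinity.

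Let $S\in\Cat_n$ be simple. Since $T_1$ and $L_1$ are local monodromies on $X_n$, the local systems considered in (V3) are modules over a single Ariki-Koike algebra. That algebra has finitely many semisimple modules of a given dimension. So (V3) applies.

We prove the second statement by induction on the length of $M\in\Cat_n$. Take a simple submodule $S$, and write $M/S$ as a quotient of a Hecke variation $U$. Then $M$ is a quotient of an extension of $U$ by $S$. Put $E=H^1(X_n,U^*\otimes S)$. The identity is a Hodge class in $E\otimes E^*$. By (V2), the universal extension
\[
0\to S\otimes E^*\to U'\to U\to0
\]
underlies an extension of variations. Every extension of $U$ by $S$ is a push-out of it, so $M$ is a quotient of $V=U'\oplus S$.

It remains to impose the quadratic relation on $V$. Let $f$ be a curve transversal to the divisor where two points collide. Its monodromy $\gamma$ is conjugate to every $T_k$. On each generalized eigenspace of $\gamma$ in $\Psi_f(V)$, the operator $(\gamma-q)(\gamma+q^{-1})$ has the same image as a power of $N$. Hence its image is a sub-MHS, and generates a subvariation $V'$ by Lemma \ref{Lemma generation}. Then $V/V'$ is a Hecke variation which maps onto $M$.
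\end{proof}

\begin{prop}\label{Prop MHS}
The algebra $\Hh_n$ is canonically an inverse limit of algebras in the category of MHS. The elements $1_\Ba$ and $y_j$ have types $(0,0)$ and $(-1,-1)$, and $\delta$ fixes $P$ pointwise. The functor $\Psi$ is an equivalence from Hecke variations to $\Hh_n$-modules in the category of MHS.
\end{prop}

\begin{proof}
Let $V$ be a Hecke variation, and let $A(V)$ be the image of $\Hh_n$ in $\End_\CC\Psi(V)$. The variation $V\otimes\Psi(V)^*$ has limit $\End_\CC\Psi(V)$, with monodromy acting by left multiplication. By Lemma \ref{Lemma generation}, the identity generates a subvariation $\BA(V)$ with limit $A(V)$. Thus $A(V)$ is a sub-MHS of $\End_\CC\Psi(V)$. The projections $A(V\oplus V')\to A(V)$ are morphisms of MHS, and $\Hh_n=\varprojlim A(V)$ by Proposition \ref{Prop existence}. This gives the first two statements.

The map $\Homl(V,V')\to\Hom_\CC(\Psi(V),\Psi(V'))$ is an injective morphism of MHS. Taking Hodge classes, we see that $\Psi$ is fully faithful. Let $M$ be a module in the category of MHS. It factors through some $A=A(V)$, which acts on $\BA=\BA(V)$ from the right by a morphism $\BA\otimes A\to\BA$. Then $\BA\otimes_AM$ is the cokernel of a morphism $\BA\otimes A\otimes M\to\BA\otimes M$. It is a Hecke variation with limit $M$.
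\end{proof}

\section{Comparison with the KLR grading}

In this section, we determine the MHS on $\Hh_n$ up to inner automorphisms. We view its bigrading as an action of the torus $(\CC^\times)^2$.

\begin{lem}\label{Lemma inner}
There are $u,u'\in1+\Fm$ with the following properties.
\begin{enumerate}
\item[(i)] Each $u\psi_ku^{-1}1_\Ba$ is homogeneous, and has type $(1,1)$ if $a_k=a_{k+1}$.
\item[(ii)] We have $\delta(z)=u'zu'^{-1}$ for all $z\in\Hh_n$.
\end{enumerate}
\end{lem}

\begin{proof}
The torus and $\delta$ preserve $P$, and commute with $\FS_n$ on it. By Lemma \ref{Lemma intertwiners} (i), they preserve $P\vf_k1_\Ba$ and its hyperplane $\Fm\vf_k1_\Ba$. They also extend to the central localization $K\rtimes\FS_n$.

Take the homogeneous component of $\vf_k1_\Ba$ whose type is that of the quotient line. Doing so for all $\Ba$, we obtain $g_k\in1+\Fm$ such that each $g_k\vf_k1_\Ba$ is homogeneous. Then $g_ks_k1_\Ba$ is an eigenvector of the torus. A Coxeter relator, evaluated at the $g_ks_k$, is an element $g$ of $1+\Fm$ such that each $g1_\Ba$ is an eigenvector. Hence $g=1$. By Lemma \ref{Lemma intertwiners} (ii), we have $g_ks_k=us_ku^{-1}$ for some $u$. If $a_k=a_{k+1}$, then $g_ks_k1_\Ba$ has square $1_\Ba$, so it has type $(0,0)$. Now (i) follows from the definition of $\psi_k$.

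Since $\delta$ is trivial on the quotient lines, we have $\delta(\vf_k)=g'_k\vf_k$ with $g'_k\in1+\Fm$. The elements $\delta(s_k)=g'_ks_k$ satisfy the Coxeter relations, and Lemma \ref{Lemma intertwiners} (ii) gives (ii).
\end{proof}

From now on, we replace $\psi_k$ by $u\psi_ku^{-1}$. This moves $R_n$ by an inner automorphism which fixes $P$.

\begin{prop}\label{Prop type}
The type of $\psi_k1_\Ba$ is the bidegree \eqref{table}.
\end{prop}

\begin{proof}
By Lemma \ref{Lemma inner}, we may assume that $x=a_k-a_{k+1}\neq0$. Let $(p,p')$ be the type.

\textit{Step 1: reduction to rank two.} By Proposition \ref{Prop MHS}, the module $\Hh_n1_\Ba/\Hh_n\Fm1_\Ba$ is $\Psi(V)$ for a Hecke variation $V$. The image $v$ of $1_\Ba$ is a Hodge class, and $v'=\psi_kv$ is a non-zero vector of type $(p,p')$. By \eqref{DL},
\begin{equation}\label{Tv}
T_kv=\frac{q-q^{-1}}{1-\zeta(x)}\,v+\beta v'\qquad(\beta\neq0).
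\end{equation}

In \eqref{corner}, let all $t_j$ with $j\neq k$ tend to $0$, and let $t_k$ range over $C=\PP^1\setminus\{0,1,\infty\}$. We obtain a variation on $C$ whose limit at $0$ is $\Psi(V)$, by (V5). Its monodromies around $0$ and $1$ are $\gamma_0=L_1\cdots L_k$ and $\gamma_1=T_k^2=1+(q-q^{-1})T_k$. By Lemma \ref{Lemma generation}, $v$ generates a subvariation $U$ with limit $\CC v\oplus\CC v'$.

The vectors $v$ and $v'$ are eigenvectors of $\gamma_0$, and the ratio of their eigenvalues is $\zeta(x)$. The monodromy around $\infty$ is conjugate to the inverse of $T_k\gamma_0T_k=L_1\cdots L_{k-1}L_{k+1}$, so its eigenvalues on $U$ have ratio $\zeta(\pm x)$. The eigenvalues of $\gamma_1$ are $q^{\pm2}$. They are distinct if $e>2$, while $\gamma_1$ is a Jordan block if $e=2$. The only possible invariant line is $\CC v'$. It is invariant if and only if $\psi_k^2v=0$, that is, $\|x\|=\|\kappa\|$.

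\textit{Step 2: first restrictions.} Since $\gamma_0$ is semisimple on $U$, passing to the limit at $0$ does not change the weights. If $U$ is irreducible, it is pure, and $p+p'=0$. If $U$ is reducible, it is not semisimple, so it is not pure by (V1). The line of lower weight is then $\CC v'$, and $p+p'<0$.

Suppose that $p\neq0$. Then the Hodge filtration of $U$ has one non-trivial step, a line bundle $\CL$. Its limit at $0$ is $\CC v$ if $p<0$, and $\CC v'$ if $p>0$. Hence $\CL$ is not flat when $p<0$, and it is not flat when $U$ is irreducible. In these cases, Griffiths transversality gives $|p|=1$. The same holds for $p'$, by complex conjugation. Therefore $(p,p')$ is one of $(0,0)$, $(-1,1)$, $(1,-1)$ if $U$ is irreducible, and one of $(-1,0)$, $(0,-1)$, $(-1,-1)$ if $U$ is reducible.

\textit{Step 3: the period map.} Assume that $p=\pm1$, and that $U$ is irreducible or $e>2$. We claim that
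\begin{equation}\label{half}
\{-px\}<1/2 .
\end{equation}
The line $\CL$ defines a non-constant holomorphic map from the universal cover of $C$ to a domain $\Omega\subset\PP^1$. If $U$ is irreducible, $\Omega$ is a disc determined by the polarization, and we give it the hyperbolic metric. If $U$ is reducible, $\Omega$ is the complement of the point $\CC v'$, and we give it the Euclidean metric. The monodromy acts by isometries in both cases; in the second, this is because both diagonal characters are unitary. So the metric pulls back to a conformal metric on $C$ of curvature $\leq0$. Its singular points in $C$ have cone angles greater than $2\pi$.

Consider a puncture, with local coordinate $t$, where the monodromy has eigenvectors $v_1,v_2$ with distinct eigenvalues $\la_1,\la_2$. The limit of $\CL$ is an eigenline, say $\CC v_1$. It lies in $\Omega$, since the monodromy has finite order. Thus $\CL$ is spanned by $v_1+\Phi(t)v_2$ with $\Phi(t)\to0$. As $\CL$ is single-valued, $\Phi$ is $t^\theta$ times a unit, where $\theta>0$ and $\zeta(\theta)=\la_1/\la_2$. The cone angle is $2\pi\theta$. The only other case is the puncture $1$ for $e=2$. There the metric has a cusp, by the nilpotent orbit theorem \cite{Sc}, and we put $\theta=0$.

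The Gauss-Bonnet formula now gives $\theta_0+\theta_1+\theta_\infty\leq1$, with strict inequality in the hyperbolic case. In the Euclidean case we have $\theta_1>0$. Hence $\theta_0+\theta_\infty<1$. We also have $\theta_0\equiv-px$ and $\theta_\infty\equiv\pm\theta_0$ modulo $\ZZ$. This forces $\theta_\infty=\theta_0=\{-px\}<1/2$, which is \eqref{half}. By complex conjugation, $p'=\pm1$ implies $\{p'x\}<1/2$ under the same assumption on $U$.

\textit{Step 4: conclusion.} Suppose that $U$ is irreducible. The vectors $v,v'$ are orthogonal for the polarization. Put $b=|q-q^{-1}|^2$. By \eqref{Tv}, we have $\gamma_1v=\alpha v+\beta'v'$ with $\beta'\neq0$ and $\alpha=1-b/(1-\zeta(x))$. Since $\gamma_1$ is an isometry, the polarization is definite if and only if $|\alpha|<1$. We compute
\[
|\alpha|^2=1-b\Big(1-\frac{\sin^2\pi\kappa}{\sin^2\pi x}\Big).
\]
So $p=0$ if and only if $\|x\|>\|\kappa\|$. If $\|x\|<\|\kappa\|$, then \eqref{half} determines the sign of $p$, in agreement with \eqref{table}.

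Suppose that $U$ is reducible and $e>2$. If $\{x\}=\|\kappa\|$, Step 3 excludes $p'=-1$, so the type is $(-1,0)$. If $\{-x\}=\|\kappa\|$, it is $(0,-1)$ for the same reason. Finally, suppose that $U$ is reducible and $e=2$. In the limit at $1$, the operator $N$ is a non-zero morphism of type $(-1,-1)$ from the quotient line to the invariant line. Hence $(p,p')=(-1,-1)$.
\end{proof}

We can now prove the main result.

\begin{thm}\label{Thm main}\
\begin{enumerate}
\item[(i)] The Hodge bigrading of $\Hh_n$ is \eqref{bidegree}. In particular, $W_{-d}\Hh_n$ is the closed span of the elements of $R_n$ of degree $\geq d$. The algebra $\He_{n,r}$ inherits an MHS, and $\gr^W\He_{n,r}$ is the cyclotomic KLR algebra.
\item[(ii)] The category of Hecke variations on $X_n$ is equivalent to the category of pairs $(M,\delta')$, where $M$ is a bigraded $R_n$-module and $\delta'$ is an automorphism of the ungraded module $M$ satisfying \eqref{delta}. The equivalence preserves the underlying module.
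\item[(iii)] A module in $\Cat_n$ underlies a variation if and only if it is gradable. In particular, this holds for all $\He_{n,r}$-modules.
\end{enumerate}
\end{thm}

\begin{proof}
By Propositions \ref{Prop MHS} and \ref{Prop type}, the two bigradings agree on topological generators. The elements $y_1^{m(a_1)}1_\Ba$ are homogeneous and fixed by $\delta$. This proves (i).

By Proposition \ref{Prop MHS}, a Hecke variation is the same as a bigraded module $M$ with an operator $\delta_M$ which satisfies \eqref{delta} and $\delta_M(zm)=\delta(z)\delta_M(m)$. By Lemma \ref{Lemma inner} (ii), the last condition says that $\delta'=u'^{-1}\delta_M$ commutes with $\Hh_n$. Since $u'\in1+\Fm$, the operator $\delta'$ satisfies \eqref{delta} if and only if $\delta_M$ does. This proves (ii).

A bigraded module is graded by $-(p+p')$. Conversely, let $M$ be a graded module. The class of $h(\Ba)-d/2$ in $\frac12\ZZ/\ZZ$, attached to $1_\Ba M_d$, is preserved by $R_n$. So we may assume that it is a constant $c\in\{0,1/2\}$. Give $1_\Ba M_d$ the type $(p,-p-d)$, where $p=h(\Ba)-d/2-c$, and take $\delta'=1$. Then (ii) gives (iii).
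\end{proof}

\section{Hodge numbers of simple modules}

In this section, we apply Theorem \ref{Thm main} to pure variations.

\para
For a graded $R_n$-module $M$, put
\[
\chi(M)=\sum_{\Ba,\,d}\dim(1_\Ba M_d)\,t^{\,h(\Ba)-d/2}.
\]
A simple module $D\in\Cat_n$ has a grading, unique up to a shift. It also underlies a pure variation, unique up to a shift of types.

\begin{thm}\label{Thm Hodge numbers}
Let $D\in\Cat_n$ be simple, and let $h^p$ be the rank of $\gr_F^p$ of the pure variation on $D$. Then there is $c\in\frac12\ZZ$ such that
\[
\sum_ph^pt^p=t^c\chi(D).
\]
Up to sign, the value of this polynomial at $t=-1$ is the signature of the braid-invariant Hermitian form on $D$.
\end{thm}

\begin{proof}
By Theorem \ref{Thm main}, $\Psi(D)$ is a bigraded $R_n$-module, and $d=-(p+p')$ is a grading of $D$. By \eqref{bidegree}, the number $p-h(\Ba)+d/2$, attached to $1_\Ba\Psi(D)^{p,p'}$, is preserved by $R_n$. As $D$ is simple, it is constant. By (V4), we have $h^p=\dim\gr_F^p\Psi(D)$, and the formula follows. The invariant Hermitian form is unique up to a real scalar, so it is a multiple of the polarization.
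\end{proof}

\para
Assume that each $Q_c$ is a power of $q^2$. Let $S^\la$ be the graded Specht module of the cyclotomic KLR algebra \cite{BKW}, and let $D^\mu$ be the graded simple modules. Write $\res\Ft\in I^n$ and $\deg\Ft$ for the residue sequence and the degree of a standard tableau $\Ft$. By \cite{BK2}, the graded decomposition numbers $d_{\la\mu}(v)$ are coefficients of the canonical basis of the level $r$ Fock space. Since $\chi$ is additive, we have
\[
\sum_{\Ft\in\Std(\la)}t^{\,h(\res\Ft)-\deg\Ft/2}=\sum_\mu d_{\la\mu}(t^{-1/2})\,\chi(D^\mu).
\]
These equations are unitriangular. Thus they compute the Hodge numbers and signatures of all simple $\He_{n,r}$-modules.

\examples
(i) Let $e=2$ and $Q_c=\pm1$. Then $h$ is constant on each block, so the Hodge numbers of a simple module are the dimensions of its graded pieces. The two-dimensional simple $\He_3$-module has graded dimension $v+v^{-1}$. This matches $H^1$ of an elliptic curve.

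(ii) Let $\kappa=1/3$, and let $D=S^{(3,1)}$, a simple $\He_4$-module. Its residue sequences are $\frac13(0,1,2,2)$ and $\frac13(0,2,1,2)$, with graded dimensions $v+v^{-1}$ and $1$. The values of $h$ are $1$ and $3/2$, so $\chi(D)=t^{1/2}(1+2t)$. This matches an eigenspace of $H^1$ of the curve $y^3=\prod_{j=1}^4(x-z_j)$, as in \cite{Mc}.

\section{Graded induction and restriction functors}

In this section, we grade parabolic restriction by realizing it as a nearby cycle functor.

\para\label{products}
By Theorem \ref{Thm main} (i), the regular module of $\He_{n,r}$ is the limit of a variation $\BH_{n,r}$. The algebra $\He_{n,r}$ acts on it from the right by a morphism of variations.

Let $\He'$ be a tensor product of Ariki-Koike algebras. Let $\BH'$ be the external product of their regular variations, on the product $Y$ of their configuration spaces. We extend $\Psi$ to $Y$ by using \eqref{corner} in each factor, and we extend $h$ by summing over the factors.

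Let $V$ be a variation on $Y$ whose monodromy factors through $\He'$. Evaluation at $1$ is a bijective morphism of MHS from $\Homl(\BH',V)$ to $\Psi(V)$. Hence $\Psi(V)$ is an $\He'$-module in the category of MHS, and evaluation gives
\begin{equation}\label{reconstruction}
\BH'\otimes_{\He'}\Psi(V)\cong V .
\end{equation}

\para
Let $n=m+k$. We embed $\He_{m,r}\otimes\He_k$ in $\He_{n,r}$ as usual, with the second factor generated by $T_{m+1},\dots,T_{n-1}$. Consider the degeneration in $X_n$, with base $X_m\times X_k$, given by
\begin{equation}\label{collision}
f(t_0,t_1;z,w)=t_0z\cup(1+t_1w).
\end{equation}
Braids in $w$ become braids in the last $k$ strands, and the loop $L_1$ of $X_k$ becomes trivial. Thus, on local systems, $\Sp_f$ is the restriction to $\He_{m,r}\otimes\He_k$. Put
\[
B_{m,k}=\Psi(\Sp_f\BH_{n,r}).
\]
By \ref{products}, this is an $(\He_{m,r}\otimes\He_k,\He_{n,r})$-bimodule in the category of MHS. Its underlying bimodule is $\He_{n,r}$. We give $1_\Bb B_{m,k}^{p,p'}1_\Ba$ the degree
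\begin{equation}\label{degree B}
2h(\Bb)-2h(\Ba)-2p .
\end{equation}
By \eqref{bidegree}, this makes $B_{m,k}$ a graded bimodule. Let $\Res_{m,k}=B_{m,k}\otimes_{\He_{n,r}}?$, and let $\Ind_{m,k}$ be its left adjoint on graded modules. We use the same notation for $\He_m\otimes\He_k\subset\He_n$.

The associativity of these functors rests on the following lemma.

\begin{lem}\label{Lemma constancy}
Let $A$ be an algebra in the category of MHS, on which $\delta$ is conjugation by an element $u'\in1+\bigoplus_{p,p'<0}A^{p,p'}$. Let $\BB$ be an $A$-module in the category of variations on a connected variety $Z$. Then the $A$-module $\Psi_g(\BB)$, graded by $p$, does not depend on $g$ up to graded isomorphism.
\end{lem}

\begin{proof}
The ungraded modules $\Psi_g(\BB)$ are isomorphic by parallel transport. An indecomposable summand $M$ of a bigraded module has a bigrading, and its grading by $p$ is unique up to a shift \cite{GG}. With $\delta_M=u'$, it becomes a module in the category of MHS.

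Now $\Hom_A(M,\BB)$ and $\Hom_A(\BB,M)$ are variations on $Z$, paired by the trace on $M$ of the composite. Let $\mathbf E$ be the quotient of the first by the kernel of this pairing. Since $\End_A(M)$ is local, $\Psi_g(\mathbf E)$ is the multiplicity space of $M$ as a direct summand of $\Psi_g(\BB)$. So the multiplicity of $M$ shifted by $p$ is $\dim\gr_F^p\Psi_g(\mathbf E)$. By (V4), this is the rank of $\gr_F^p\mathbf E$, which does not depend on $g$.
\end{proof}

\begin{thm}\label{Thm graded Res}
The functors $\Res_{m,k}$ and $\Ind_{m,k}$ are graded lifts of restriction and induction for $\He_{m,r}\otimes\He_k\subset\He_{m+k,r}$. For all $m,k,l$, there are isomorphisms of graded functors
\begin{align*}
(\Res_{m,k}\boxtimes\Id)\circ\Res_{m+k,l}&\cong(\Id\boxtimes\Res_{k,l})\circ\Res_{m,k+l},\\
\Ind_{m+k,l}\circ(\Ind_{m,k}\boxtimes\Id)&\cong\Ind_{m,k+l}\circ(\Id\boxtimes\Ind_{k,l}).
\end{align*}
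\end{thm}

\begin{proof}
The first statement holds by construction. By adjunction, it is enough to prove the first isomorphism. Put $n=m+k+l$, $Y=X_m\times X_k\times X_l$, and
\[
Z=\{(c_1,c_2,b_0,b_1,b_2)\in(\CC^\times)^5\mid c_1\neq c_2\}.
\]
Specialize $\BH_{n,r}$ along the degeneration
\[
b_0t_0z\cup(c_1+b_1t_1w)\cup(c_2+b_2t_2w')
\]
with base $Z\times Y$, and then apply $\Psi$ in the direction of $Y$. We obtain a variation $\BB$ on $Z$. The algebra $A=\He_{m,r}\otimes\He_k\otimes\He_l\otimes\He_{n,r}^{\mathrm{op}}$ acts on it by a flat map, which is a morphism of MHS on each fiber by \ref{products}. By Lemma \ref{Lemma inner} (ii), the hypothesis of Lemma \ref{Lemma constancy} holds for $A$.

By \eqref{reconstruction} and the exactness of nearby cycles, the bimodule of a composite of restriction functors is obtained by applying the two specializations in turn, and then $\Psi$. By \eqref{collision}, the composite degenerations for the two sides are
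\[
c\big(t_0z\cup(1+t_1w)\big)\cup(1+t_2w')
\quad\text{and}\quad
t_0z\cup\big(1+c(t_1w\cup(1+t_2w'))\big),
\]
where $c,t_0,t_1,t_2$ tend to $0$. By (V5), we may let $c$ tend to $0$ last. Hence the two bimodules are the limits of $\BB$ along the curves
\[
c\mapsto(c,1,c,c,1)\quad\text{and}\quad c\mapsto(1,1+c,1,c,c).
\]
By Lemma \ref{Lemma constancy}, they are isomorphic as bimodules graded by $p$. In a tensor product, the intermediate terms in $h$ of \eqref{degree B} cancel. So the isomorphism respects the degree \eqref{degree B}.
\end{proof}

\remark
It follows that the graded Grothendieck groups of the $\He_k$ form an associative $\ZZ[v,v^{-1}]$-algebra, which acts on those of the $\He_{n,r}$. In the basis of simple modules, the structure constants lie in $\ZZ_{\geq0}[v,v^{-1}]$. The use of constant Hodge numbers to obtain associativity is due to \cite{BFM}, where it is applied to rings. We do not claim that the isomorphisms in Theorem \ref{Thm graded Res} satisfy the pentagon identity.

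\section{Relations with cyclotomic $q$-Schur algebras and category $\CO$}

In this section, we lift Theorem \ref{Thm graded Res} to highest weight covers.

\para
For an $r$-composition $\mu$ of $n$, put $n_c=|\mu^{(1)}|+\dots+|\mu^{(c-1)}|$ and
\[
x_\mu=\sum_{w\in\FS_\mu}q^{\ell(w)}T_w,\qquad
u_\mu=\prod_{c=1}^r\prod_{j=1}^{n_c}(L_j-Q_c),\qquad
M^\mu=\He_{n,r}x_\mu u_\mu .
\]
Let $\BM$ be the direct sum of the $M^\mu$, where each component of $\mu$ has a fixed number of parts, at least $n$. We take $\Sc_{n,r}=\End_{\He_{n,r}}(\BM)^{\mathrm{op}}$, with Schur functor $\BM\otimes_{\Sc_{n,r}}?$. We write $\Sc_k$ for the $q$-Schur algebra attached to $\He_k$. The next lemma is known from \cite{SW}; we check it in our normalization.

\begin{lem}
Each $M^\mu$ is gradable. Hence $\Sc_{n,r}$ is a graded algebra.
\end{lem}

\begin{proof}
Let $\Hh_\mu$ be the subalgebra generated by $P$ and the $T_k$ with $s_k\in\FS_\mu$. Its polynomial representation $P$ is induced from the character $T_k\mapsto q$. Thus $\He_{n,r}x_\mu\cong\He_{n,r}\otimes_{\Hh_\mu}P$. For the generators $\psi_k$ of \S1, $P$ is a completed graded module when $1_\Ba$ is placed in degree $\sum_{j<l}\ve(a_l,a_j)$.

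The module $M^\mu$ is the image of multiplication by $u_\mu$ on the second factor. Up to an $\FS_\mu$-invariant unit, $u_\mu$ equals $\sum_\Ba1_\Ba\prod y_j$, where the product runs over the pairs $(c,j)$ with $j\leq n_c$ and $a_j=\rho_c$. This element is homogeneous on each $\FS_\mu$-orbit in $I^n$, so the image is a graded submodule.
\end{proof}

\begin{cor}\label{Cor Schur}
Consider a right exact functor between $(\Sc_{m,r}\otimes\Sc_k)\cmod$ and $\Sc_{m+k,r}\cmod$, in either direction. Assume that it preserves projective modules, and that the Schur functors intertwine it with parabolic induction or restriction. Then it has a graded lift, and these lifts satisfy the associativity of Theorem \ref{Thm graded Res}. This applies to the following functors.
\begin{enumerate}
\item[(i)] For $r=1$, the tensor product of polynomial representations of quantum $GL_N$ of degrees $m$ and $k$, where $N\geq m+k$.
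\item[(ii)] For $k=1$, the induction and restriction functors of \cite{W}.
\item[(iii)] The functors of \cite{BE} for $G(r,1,m)\times\FS_k\subset G(r,1,m+k)$, whenever the categories $\CO$ involved are equivalent to the module categories of the Schur algebras as highest weight covers.
\end{enumerate}
\end{cor}

\begin{proof}
Write $\He'=\He_{m,r}\otimes\He_k$, and let $\BM'$ be the external product of the modules $\BM$ for its two factors. A projective $\Sc_{m+k,r}$-module is recovered from its image $M$ under the Schur functor as $\Hom(\BM,M)$. A right exact functor is determined by its restriction to projective modules. Hence our functor is tensoring with
\[
\Hom_{\He_{m+k,r}}(\BM,\Ind_{m,k}\BM')\quad\text{or}\quad\Hom_{\He'}(\BM',\Res_{m,k}\BM).
\]
Both bimodules are graded. On graded projective modules, the resulting functors correspond to $\Ind_{m,k}$ and $\Res_{m,k}$, so the associativity carries over.

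The functors in (i), (ii) and (iii) are exact, preserve projective modules, and commute with the Schur or KZ functors, by \cite{BDK}, \cite{W} and \cite{Sh} respectively.
\end{proof}

\end{document}
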